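\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\g{\mathfrak g}
\def\p{\mathfrak p}
\def\ul{{\underline\lambda}}
\def\um{{\underline\mu}}
\def\wt{\widetilde}
\def\wh{\widehat}
\def\D{\mathsf D}
\def\K{\mathsf K}
\def\VV{\mathbb V}
\def\one{\mathbf 1}
\def\ct{\circledast}
\def\A{\mathcal A}\def\B{\mathcal B}\def\C{\mathcal C}\def\E{\mathcal E}
\def\G{\mathcal G}\def\M{\mathcal M}\def\O{\mathcal O}\def\P{\mathcal P}
\def\Q{\mathcal Q}\def\R{\mathcal R}\def\T{\mathcal T}\def\U{\mathcal U}
\def\V{\mathcal V}\def\W{\mathcal W}\def\X{\mathcal X}\def\Y{\mathcal Y}
\def\bv{\mathbf v}\def\bw{\mathbf w}\def\bb{\mathbf b}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\res}{res}
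\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\coev}{coev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wgt}{wt}

\title{Finite-dimensional knot homologies\\ from quiver Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every simple Lie algebra and every irreducible representation, we construct a bigraded knot homology of finite total dimension whose Euler characteristic is the normalized Reshetikhin--Turaev polynomial. It is the value on long knots of an action of tangles on derived categories of cyclotomic KLRW algebras, over any field. The representation need not be minuscule, so types $E_8$, $F_4$ and $G_2$ are included.
\end{abstract}

\tableofcontents

\section{Introduction}

Fix a simple complex Lie algebra $\g$, a field $k$, and a list $\ul=(\lambda_1,\dots,\lambda_\ell)$ of dominant weights. Place $\ell$ red points on a line and label them by the $\lambda_j$. These data determine two graded linear categories:
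\begin{itemize}
\item The KLRW category $\wt T^\ul$. An object is a configuration of black points on the line, labelled by simple roots. Morphisms are dotted strand diagrams modulo local relations.
\item Its cyclotomic quotient $T^\ul$, in which every configuration whose leftmost point is black becomes zero.
\end{itemize}
Adding a black point on the far right gives functors $F_i$, and $T^\ul$ categorifies the $U_q(\g)$-module $V_{\lambda_1}\otimes\dots\otimes V_{\lambda_\ell}$. Webster used this to categorify all Reshetikhin--Turaev link invariants \cite{We}. In type ADE, Aganagic, Danilenko, Li, Shende and Zhou found the cylindrical form of $\wt T^\ul$ inside the Fukaya--Seidel category of a Coulomb branch \cite{ADLSZ}. Their theorem belongs to Aganagic's program of producing knot homologies for all Lie algebras by Floer theory \cite{Ag}, carried out for $\mathfrak{sl}_2$ in \cite{LS}.

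Both approaches give finite-dimensional homology for minuscule representations. Aganagic's link invariants are formulated in that case, and Webster's are infinite-dimensional already for the unknot labelled by the adjoint representation of $\mathfrak{sl}_2$. The cause is that $T^\lambda$ usually has infinite global dimension. Finite-dimensional theories exist for further families of labels in type A; see for instance \cite{Kh,Ho,RW}. But $E_8$, $F_4$ and $G_2$ have no nontrivial minuscule representation, and we know of no earlier finite-dimensional knot homology for them.

We show that for knots the difficulty disappears, for all $\g$ and all $\lambda$, once the knot is cut open.

\subsection{Knot homology}

Write $\D(-)$ for the derived category of graded modules, and $\lambda^*=-w_0\lambda$. We first construct tangle functors of the kind introduced by Webster.

\begin{theorem}\label{t:tangle}
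Let $\tau$ be an oriented tangle diagram labelled by dominant weights. Let $\ul,\ul'$ be the labels at its bottom and top, with $\lambda$ read as $\lambda^*$ on downward strands. There is a functor
$$\Phi_\tau:\D(T^\ul)\to\D(T^{\ul'})$$
commuting with the $F_i$. Up to isomorphism, it is compatible with stacking of diagrams and invariant under regular isotopy.
\end{theorem}

Let $\tau$ be a long diagram of a knot $K$, labelled by $\lambda$. The highest weight part of $\D(T^\lambda)$ is $\D(k)$, so $\Phi_\tau$ acts there by tensoring with a complex of graded vector spaces. We define $H_{\g,\lambda}(K)$ to be its cohomology, after an overall shift fixed in \eqref{e:H}. Our main result is:

\begin{theorem}\label{t:main}
For every $\g$, $\lambda$ and $k$, the bigraded vector space $H_{\g,\lambda}(K)$ is an invariant of the oriented knot $K$. Moreover:
\begin{enumerate}
\item It has finite total dimension.
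\item Its graded Euler characteristic is the Reshetikhin--Turaev invariant of $K$, with zero framing and label $V_\lambda$, divided by that of the unknot.
\item It is $k$ for the unknot, and $H_{\g,\lambda}(K\#K')\cong H_{\g,\lambda}(K)\otimes H_{\g,\lambda}(K')$.
\end{enumerate}
\end{theorem}

\subsection{Splitting of crossings}

The functor $\Phi_\tau$ is computed by bar complexes which are in general unbounded, so (1) asserts a large cancellation. The model for our proof is the universal knot invariant \cite{La}. One writes each $R$-matrix as a finite sum of tensors $u\otimes u'$, and multiplies the factors in the order in which the knot meets them.

We lift this to categories. The category $\D(T^{\lambda,\lambda})$ is glued from tensor products of weight spaces of $\D(T^\lambda)$, so the braiding has ``matrix coefficients''. Theorem \ref{t:split} says that, after tensoring with a finite-dimensional exterior algebra, each coefficient is a finite iterated cone of functors $u\otimes u'$, where $u$ and $u'$ preserve perfect complexes. The reason is that the two strands interact only through a quiver Hecke algebra with no red points, and in finite type that algebra has finite global dimension.

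After splitting all crossings, a closed component would give Hochschild homology over $T^\lambda$, which is often infinite. A long knot gives only a composite of functors preserving perfect complexes.

\subsection{Tensor products of categories}

The argument needs a braiding defined against an \emph{arbitrary} action of the quiver Hecke category, and natural in that action. We therefore build the tangle functors from a tensor product of such actions, in Sections \ref{s:terms}--\ref{s:tensor}.

That tensor product is a tool here, and the idea of it is Rouquier's. Constructions in special cases appear in \cite{MR,McM,ER}. Shende and Zhou \cite{SZ} explain how it arises by gluing disks with stops, and announce a symplectic construction for general $\g$ with Aganagic and LePage. Our ``terms'' are an algebraic substitute for systems of disjoint arcs in such a disk. The standard objects, and the simple module used for cups and caps, are Webster's.

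\begin{remark}
We do not obtain finiteness for links with closed components. We also expect $H_{\g,\lambda}$ to be the reduced form of Webster's homology, since the categories and the invariant module are his. We neither prove nor use this comparison. No Floer theory is used.
\end{remark}

\section{Review of KLRW categories}\label{s:review}

\subsection{Conventions}

Let $X$ be the weight lattice, with its invariant form. Fix an ordering of the simple roots $\alpha_i$, let $a_{ij}$ be the Cartan matrix, and put $\lambda^i=2(\alpha_i,\lambda)/(\alpha_i,\alpha_i)$. Gradings take values in $\mathbb Q$, and a map of degree $d$ is a degree zero map $q^dM\to N$. A \emph{shift} is any functor $q^d[m]$.

Functors between derived categories preserve colimits and are linear over $\D(k)$. A \emph{finite extension} of some objects or functors is a finite iterated cone of their shifts; summands are not allowed. We write $\K(-)$ for the Grothendieck group of compact objects, tensored with the fraction field of $\mathbb Z[q^{\mathbb Q}]$.

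Set
$$\zeta_{ii}(u,v)=\frac1{u-v},\qquad \zeta_{ij}(u,v)=u^{-a_{ij}}-v^{-a_{ji}}\quad(i<j,\ a_{ij}\ne0),$$
and $\zeta_{ij}=1$ in all other cases. We describe $\wt T^\ul$ through its faithful polynomial representation \cite{KL,Ro}, \cite[\S4]{We}. Objects are words in black letters $i$ and the red letters $\lambda_1,\dots,\lambda_\ell$, the latter in this order. A black strand $a$ labelled $i$ carries a variable $x_a$ of degree $(\alpha_i,\alpha_i)$. Morphisms are sums of label-preserving permutations with rational coefficients. They are generated by:
\begin{itemize}
\item the dots $x_a$;
\item the crossing $\psi=(s+\delta_{ij})\,\zeta_{ij}(x_a,x_b)$ of adjacent black letters $a,b$ labelled $i,j$, where $s$ is the transposition;
\item the passage of a black letter across a red letter $\lambda$, with coefficient $x_a^{\lambda^i}$ rightwards and $1$ leftwards.
\end{itemize}
A word is \emph{violating} if it begins with a black letter, and $T^\ul$ is the quotient by violating words. With no red letters we get the monoidal quiver Hecke category $\R$. Its part with black letters summing to $\nu$ is the algebra $R_\nu$. We put $\U=\D(\R)$.

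\subsection{Known results}

\begin{enumerate}
\item[(F1)] $R_\nu$ is free over the polynomial ring, with basis the products of crossings $\psi_w$ along chosen reduced words. It is finite over the central polynomial ring $Z_\nu$ of symmetric polynomials. Its graded simple modules are absolutely simple \cite{KL,Ro}.
\item[(F2)] $R_\nu$ has finite graded global dimension \cite{Ka,McN,BKM}.
\item[(F3)] $T^\lambda$ is finite-dimensional, it is a quotient of $\R$, and $\K(T^\lambda)=V_\lambda$ \cite{KK,We}. Let $\bv_+$ be the word with no black letter. Suppose $\mu_0=\lambda$ and $\mu_j=s_{i_j}\mu_{j-1}=\mu_{j-1}-n_j\alpha_{i_j}$ with $n_j\ge0$. Then $F_{i_m}^{n_m}\cdots F_{i_1}^{n_1}\bv_+$ is a sum of $\prod n_j!$ shifts of one projective. That projective has endomorphism ring $k$ and generates the weight space $\mu_m$ \cite{CR,KK}. For $\mu_m=w_0\lambda$ we call it $\bv_-$.
\item[(F4)] $T^{\lambda,\lambda^*}$ has a simple module $L$ of weight zero which is killed by all the $F_i$ and by their right adjoints, the restriction functors $E_i$ \cite[\S7.1]{We}. Reflecting diagrams vertically gives such a module on the other side.
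\end{enumerate}

\section{Terms}\label{s:terms}

\subsection{Definition}

A \emph{term} in variables $v_1,\dots,v_n$, with $n\ge0$, is an expression containing each variable once and in order. It is formed using a strictly associative product with unit $1$, \emph{black brackets} $F_i(\ )$, and \emph{red brackets} $r_\lambda(\ )$. Each variable is given a weight in $X$. One variable may be \emph{marked}. Red brackets occur only in marked terms, and each must contain the marked variable. The \emph{profile} of a term consists of the weights of its variables, the marking, and the red labels listed from the inside out.

The \emph{letters} of a term are its variables and brackets. We order them by $\prec$, placing each bracket at its closing parenthesis, and call the result the \emph{word} of the term. For example, $F_i(v_1F_j(v_2))$ has word $v_1v_2\,j\,i$. Black and red letters have weights $-\alpha_i$ and $\lambda$. The weight of a term is the sum over its letters.

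For a black bracket $a$, let $a^-\le a^+$ count the variables to the left of its opening and closing parentheses. If $a$ has label $i$, let $\zeta(a,y)$ be $\zeta_{ij}(x_a,x_y)$, $x_a^{\lambda^i}$ or $1$, according as the letter $y$ is black with label $j$, red with label $\lambda$, or a variable. For a term $S$, put $\zeta(a,S)=\prod_{y\in S}\zeta(a,y)$.

A \emph{matching} $w:T\to T'$ of terms with the same profile is a label-preserving bijection of black brackets such that $a^\pm\le(wa)^\pm$ for all $a$. We extend it by the identity on other letters. It is \emph{null} if $a^+\le(wa)^-$ for some $a$, and \emph{admissible} otherwise. A composite with a null factor is null. So there is a linear category $\G$ whose morphisms are sums $\sum f_ww$ over admissible matchings, where $f_w$ is rational in variables $x_a=x_{wa}$. Composition multiplies coefficients and sends null matchings to zero. A term with a bracket containing no variable is a zero object.

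We may substitute a term $S$ for a variable $v_j$ of the same weight, provided $S$ is marked exactly when $v_j$ is. For $fw:T\to T'$ and $gu:S\to S'$, set
\begin{equation}\label{e:subst}
(fw)\circ_j(gu)=fg\prod_{a^+<j\le(wa)^+}\zeta(a,S)\ \cdot(w\sqcup u).
\end{equation}
The product is over the black letters which pass $v_j$. Substitution changes the numbers $a^\pm$ by monotone maps, so it preserves matchings and null matchings. It is a bifunctor, because a black letter passes $v_j$ at most once along a composite, and $\zeta(a,S)$ is unchanged by matchings of $S$. It is strictly associative, because $a$ passes $v_j$ exactly when it passes each variable substituted there. Thus $\G$ is a coloured planar operad in linear categories.

To grade it, define an antisymmetric function on pairs of letters by
$$\kappa(a,y)=-(\wgt a,\wgt y)-\deg\zeta(a,y),\qquad \kappa(v,r)=(\wgt v,\wgt r),$$
for $a$ black, $v$ a variable and $r$ red. The second formula also holds with $v$ black. Say $w$ \emph{inverts} $y\prec y'$ if $wy\succ wy'$. For homogeneous $f$, let $\deg(fw)$ be $\deg f$ plus the sum of $\kappa(y,y')$ over inverted pairs. This is additive under composition by antisymmetry. It is additive under \eqref{e:subst} because $\kappa(a,y)+\deg\zeta(a,y)$ and $\kappa(y,r)$ are additive in $\wgt y$.

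\begin{definition}
$\T\subset\G$ is the suboperad containing all terms and generated by the following morphisms, for all weights and markings:
\begin{enumerate}
\item the dots and crossings of Section \ref{s:review}, on terms in one variable;
\item $\iota:F_i(v_1)v_2\to F_i(v_1v_2)$ and $\pi:F_i(v_1v_2)\to v_1F_i(v_2)$, with coefficient $1$;
\item the \emph{red moves} $r(v_1)v_2\cong r(v_1v_2)$ and $v_1r(v_2)\cong r(v_1v_2)$, with coefficient $1$, and their inverses.
\end{enumerate}
\end{definition}

An \emph{instance} of a morphism is obtained by substituting terms into it, and then substituting it into a term. Every morphism of $\T$ is a linear combination of composites of instances of generators. We have $\pi\iota=0$, and we call the instances
\begin{equation}\label{e:leib}
C[F_i(A)B]\xrightarrow{\ \iota\ }C[F_i(AB)]\xrightarrow{\ \pi\ }C[A\,F_i(B)]
\end{equation}
\emph{Leibniz complexes}. Here $C[\ ]$ is a surrounding term. They are stable under substitution. For a profile $\p$, let $\O(\p)$ be the quotient of $\D(\T(\p))$ by the Leibniz complexes.

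\subsection{Straight terms}

A term is \emph{straight} if all its brackets open at the far left, none is empty, and all red letters precede the variable following the marked one. It is determined by its word. Let $\P(\p)\subset\T(\p)$ be the full subcategory of straight terms. For one variable this is $\wt T^\ul$.

The \emph{length} of a matching $w$ is the number of pairs of black letters it inverts. Let $\zeta_w=\prod\zeta(a,y)$, over the inverted pairs $a\prec y$ with $a$ black.

\begin{lemma}\label{l:basis}
Let $P$ be straight, and let $T$ be any term of the same profile.
\begin{enumerate}
\item For each admissible $w:P\to T$, some $\phi_w\in\T(P,T)$ equals $\zeta_ww$ plus shorter matchings.
\item If $w$ has maximal length among the matchings occurring in $f\in\T(P,T)$, then $f_w\in\zeta_wk[x]$.
\end{enumerate}
Hence any elements with leading terms $m\zeta_ww$, one for each admissible $w$ and each monomial $m$, form a $k$-basis of $\T(P,T)$.
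\end{lemma}

\begin{proof}
We may assume $T$ has no empty bracket. Let $W_T$ be the term with the same word whose brackets all open at the far left. The identity matching $\pi_T:W_T\to T$ is a composite of instances of $\pi$ and red moves.

(1) Write the permutation of letters as a reduced product of adjacent transpositions. Black letters pass variables only rightwards, so each transposition is realized by a crossing, an instance of $\iota$, or a red move. Compose these and follow by $\pi_T$.

(2) First suppose there are no red letters. We need two facts about Bruhat order. Let $w:P\to W_T$ be a matching, possibly ignoring labels, and let it invert $a\prec a'$. Put $b=wa'$ and $b'=wa$, so that $b\prec b'$, and exchange the two targets.

The result is again a matching, since $a^+\le a'^+\le b^+\le b'^+$. If $w$ was null as a map to $T$, so is the result. Indeed, if $a'^+\le b^-$ then $a^+\le b^-$. If $a^+\le b'^-$, then either $b$ lies inside $b'$ and $a^+\le b^-$, or $b$ lies to the left of $b'$ and $a'^+\le b^+\le b'^-$. So both the matchings and the null matchings are closed downwards in Bruhat order. The first fact holds for $W_T\to W_{T'}$ by the same proof.

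Let $\R_+(W,W')$ consist of the morphisms of $\R$, between the black words of $W$ and $W'$, which involve only matchings $W\to W'$. These spaces are closed under composition. Since $\psi_w$ involves only permutations $\le w$, (F1) shows that the $\psi_w$ with $w$ a matching span $\R_+(W,W')$ over $k[x]$.

Each instance $g:T\to T'$ of a generator satisfies $g\pi_T=\pi_{T'}\tilde g$ for some $\tilde g\in\R_+(W_T,W_{T'})$. This is clear for dots, crossings and $\pi$. For $\iota$ as in \eqref{e:leib}, let $\tilde g$ be the product of crossings carrying the bracket $a$ past the black letters of $B$. Its leading coefficient is $\zeta(a,B)$. Each other term sends $a$ to a bracket of $B$, and so is killed by $\pi_{T'}$.

Therefore $\T(P,T)\subset\pi_T\R_+(P,W_T)$. By the second fact, $\pi_T\psi_w=0$ for null $w$. So $\T(P,T)$ is spanned over $k[x]$ by the $\pi_T\psi_w$ with $w$ admissible, which gives (2).

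Now allow red letters. Erasing them turns each instance of a generator into a monomial multiple of such an instance or of an identity. So $f_w$ is a polynomial multiple of the black--black factors of $\zeta_w$. These factors have order zero along each hyperplane $x_a=0$.

Moreover, in any morphism of $\T$, the coefficient of any matching $u$ vanishes along $x_a=0$ to order at least $\sum\lambda^i$. Here $i$ labels $a$, and the sum is over red brackets inside $ua$ but not inside $a$. This holds for instances of generators and is preserved by composition.

For our $w$, these red brackets are exactly those with $a\prec r\prec wa$. Indeed, as $P$ is straight, $a\prec r$ means that $a$ does not contain $r$. If $r\prec wa$ but $wa$ does not contain $r$, then $wa$ opens after the marked variable, and admissibility forces $r\prec a$. This accounts for the remaining factors of $\zeta_w$.
\end{proof}

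Call a term \emph{standard} if it is a product of terms in one variable each.

\begin{proposition}\label{p:straight}
The natural functor $\D(\P(\p))\to\O(\p)$ is an equivalence. In $\O(\p)$, every term is a finite extension of standard terms, and also of straight terms.
\end{proposition}

\begin{proof}
Write \eqref{e:leib} as $T_1\to T\to T_2$, and let $P$ be straight. For an admissible $w:P\to T$, let $a$ be the letter sent to the displayed bracket. The variable $v_{a^+}$ lies in $A$ or in $B$. Accordingly $w$ is admissible for $T_1$ or for $T_2$, and this partitions the admissible matchings.

In the first case $a$ precedes every letter sent into $B$. So $\iota$ adds a fixed number to the length, and turns the leading coefficient $\zeta_w$ for $T_1$ into that for $T$. In the second case $\pi$ preserves lengths and leading coefficients. By Lemma \ref{l:basis}, $\T(P,-)$ takes \eqref{e:leib} to a short exact sequence. Hence the functor is fully faithful.

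Given a nonzero term, use red moves to shrink each red bracket to a single factor. If some black bracket contains several variables, an innermost such has the form $F_i(AB)$ with variables in both $A$ and $B$. Apply \eqref{e:leib} and repeat. The term becomes a finite extension of standard terms, one for each way of assigning to every black bracket one of its variables.

For a straight term, assigning the last variables gives the standard term with the same word. All other choices decrease $\sum a^+$. By induction on this sum, standard terms are finite extensions of straight ones.
\end{proof}

\subsection{Reflection}

Let $T^\dagger$ be $T$ with all products reversed. Let $N_T=\prod\zeta(a,y)$, over black brackets $a$ and letters $y$ inside $a$. For $fw:T\to T'$ define
$$(fw)^\dagger=f\,\frac{N_T}{N_{T'}}\,w^{-1}:T'^\dagger\to T^\dagger .$$

\begin{lemma}\label{l:reflect}
After forgetting gradings, $\dagger$ is an anti-automorphism of $\T$. It reverses the order of variables, commutes with substitution, and preserves Leibniz complexes.
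\end{lemma}

\begin{proof}
It is clearly a contravariant automorphism of $\G$. We have $N_{T\circ_jS}=N_TN_S\prod_{a\ni v_j}\zeta(a,S)$, and $a$ contains $v_j$ exactly when $a^-<j\le a^+$. So the ratio of the $N$'s converts the factor in \eqref{e:subst} into the same product over brackets whose \emph{opening} parenthesis passes $v_j$. That is the factor for the reflected matching. Finally, $\dagger$ fixes dots and $\psi$, exchanges $\iota$ with $\pi$, exchanges the two red crossings, and permutes the red moves.
\end{proof}

\section{Gluing}

Let $\P,\Q$ be categories of straight terms with at least one variable. Write $z\cdot y$ for the substitution of $z\in\P$ into the first variable of $y\in\Q$. Assume the results are straight, lying in a category $\P'$. On words and morphisms this is plain juxtaposition, since no letter passes the first variable.

\begin{lemma}\label{l:shuffle}
For $u\in\P'$, composition with the elements $\phi_\sigma$ gives isomorphisms
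\begin{align*}
\P'(u,z\cdot y)&\cong\textstyle\bigoplus_\sigma\P(z_\sigma,z)\otimes\Q(y_\sigma,y),\\
\P'(z\cdot y,u)&\cong\textstyle\bigoplus_\sigma\P(z,z_\sigma)\otimes\Q(y,y_\sigma),
\end{align*}
up to shifts of the summands, and natural in $z$ and $y$. Here $\sigma$ runs over the ways of dividing the letters of $u$ into subwords $z_\sigma\in\P$ and $y_\sigma\in\Q$ for which $u\to z_\sigma\cdot y_\sigma$, respectively $z_\sigma\cdot y_\sigma\to u$, is a matching.
\end{lemma}

\begin{proof}
Each matching factors uniquely into such a $\sigma$ and a pair of matchings in $\P$ and $\Q$. Its inverted pairs are the disjoint union of those of the factors. So lengths add and the $\zeta_w$ multiply. Apply Lemma \ref{l:basis}.
\end{proof}

Substituting one-variable terms makes $\O(\p)$ a right $\U$-module in each variable. Applying brackets on the outside makes it a left $\U$-module.

\begin{proposition}\label{p:glue}
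Substitution induces the following equivalences.
\begin{enumerate}
\item $\O(v,v)\otimes_\U\O(\p)\simeq\O(\p,v)$ using the first variable, and $\O(v,v)\otimes_\U\O(\p)\simeq\O(v,\p)$ using the second. Here $\p$ is any profile.
\item $\O(v,r_\lambda)\otimes_\U\O(\p)\simeq\O(\p,r_\lambda)$, where an outermost red bracket is added. Here the marked variable of $\p$ is the first or the last.
\end{enumerate}
\end{proposition}

\begin{proof}
All these functors preserve compact objects, so we may forget gradings. Passing to opposite categories of compact objects commutes with relative tensor products. By Lemma \ref{l:reflect} it therefore suffices to treat the first variable in (1) and the last in (2). In both cases we append a letter $\diamond$, a variable or a red letter, to straight words.

If $\p$ has no variables, the left side of (1) is the quotient of $\O(v,v)$ by the words with a black letter between $v_1$ and $v_2$. There are no morphisms from the other words to these. So the quotient is $\U$, as required.

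Otherwise let $\P=\P(\p)$ and $\Q=\P(v,\diamond)$. Put
$$\X=\D(\P),\qquad\C=\D(\Q),\qquad\C'=\D(\P'),\qquad\A=\C\otimes_\U\X.$$
The functor $G:\A\to\C'$ hits the generators, and we must show that it is fully faithful. The \emph{height} of a word is the number of letters after $\diamond$. Let $\C_h$ and $\C'_h$ be generated by the words of height $\le h$. Their right orthogonals consist of the complexes vanishing on those words.

\emph{Step 1.} For $N\in\C$, Lemma \ref{l:shuffle} gives
\begin{equation}\label{e:shuffle}
(z\cdot N)(u)=\textstyle\bigoplus_\sigma\P(z_\sigma,z)\otimes N(y_\sigma),
\end{equation}
and $y_\sigma$ has height at most that of $u$. So $z\cdot(-)$ takes $\C_h$ to $\C'_h$ and $\C_h^\perp$ to $(\C'_h)^\perp$. Taking $\P=\R$, we see that $\C_h$ and $\C_h^\perp$ are $\U$-submodules. The projections onto them are then $\U$-linear, so the decomposition survives tensoring with $\X$. We obtain $\A_h\subset\A$, and $G$ takes $\A_h$ and $\A_h^\perp$ to $\C'_h$ and $(\C_h')^\perp$.

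Suppose $G$ is fully faithful on $\A_h$. Decomposing $a'$, we find that $G$ is an isomorphism on $\Hom(a,a')$ whenever $a\in\A_h$. The second formula of Lemma \ref{l:shuffle} gives the same conclusion for the opposite categories. Hence $G$ is also an isomorphism on $\Hom(a,a')$ whenever $a$ is compact and $a'\in\A_h$.

\emph{Step 2.} For a black word $\bb$ of length $h$, let $N_\bb$ be the projection of $v\diamond\bb$ to $\C_{h-1}^\perp$. It is supported on the words $v\diamond\bb'$ of height $h$. Let $\W_h$ be generated by the $N_\bb$. When $u=z'\diamond\bb'$ has height $h$, only one summand of \eqref{e:shuffle} survives, so
$$\Hom(z'\cdot N_{\bb'},z\cdot N_\bb)=(z\cdot N_\bb)(z'\diamond\bb')=\P(z',z)\otimes\Hom(N_{\bb'},N_\bb).$$
Thus $\W_h\otimes\X\simeq\C'_h/\C'_{h-1}$. For $\P=\R$ this says that $\C_h/\C_{h-1}$ is the free module $\W_h\otimes\U$. So $\A_h/\A_{h-1}\simeq\W_h\otimes\X$ too, and $G$ is an equivalence on these subquotients.

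\emph{Step 3.} Assume $G$ is fully faithful on $\A_{h-1}$, and let $a,a'\in\A_h$ be compact. Decompose $a'$ into parts in $\A_{h-1}$ and $\A_{h-1}^\perp$. Step 1 handles maps from $a$ to the first part, and Step 2 maps to the second. So $G$ is fully faithful on $\A_h$, and we conclude by induction.
\end{proof}

\section{Tensor products and braiding}\label{s:tensor}

Let $\VV$ be the $\infty$-category of cocomplete $\D(k)$-linear $\infty$-categories. In a larger universe it is presentably symmetric monoidal \cite[\S4.8]{HA}. We use three general facts.
\begin{enumerate}
\item[(i)] Sending a graded linear category with a set of complexes to the quotient of its derived category is a symmetric monoidal functor to $\VV$. This follows from the universal property of quotients.
\item[(ii)] Sending a $\VV$-enriched category $\E$ to the category $\wh\E$ of enriched functors $\E\to\VV$ is a symmetric monoidal functor to presentable $\VV$-modules \cite{RZ}. The functors $Y^e=\E(e,-)$ generate $\wh\E$ under colimits and the action of $\VV$.
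\item[(iii)] Localization of $\infty$-categories commutes with finite products \cite[\S4.1.7]{HA}. So algebra structures, module structures and their morphisms descend to localizations whenever they preserve the inverted maps.
\end{enumerate}

A \emph{2-representation} is a family $\X=(\X_\mu)_{\mu\in X}$ in $\VV$ with an action of $\U$, in which $F_i$ lowers weight by $\alpha_i$. These form an $\infty$-category $\B$. Let $\U^\mu$ be the free 2-representation on an object $1_\mu$ of weight $\mu$. Let $\one$ be $\D(k)$ in weight zero; it is the quotient of $\U^0$ by its nonzero weights.

\subsection{The tensor product}

\begin{proposition}\label{p:tensor}
$\B$ has a monoidal structure $\ct$ with unit $\one$, which is $\VV$-linear in each factor. There are natural, associative and unital functors $\boxtimes:\X_\mu\otimes\Y_\nu\to(\X\ct\Y)_{\mu+\nu}$ with the following properties.
\begin{enumerate}
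\item For $y\in\Y_\nu$ there are natural exact triangles
$$q^{(\alpha_i,\nu)}F_ix\boxtimes y\to F_i(x\boxtimes y)\to x\boxtimes F_iy.$$
\item The functors $\boxtimes$ are fully faithful, and their images form a semiorthogonal decomposition. Maps from the component $(\mu,\nu)$ to the component $(\mu',\nu')$ vanish unless $\nu'\ge\nu$.
\item Suppose $\X,\Y$ are compactly generated and the $F_i$ preserve compact objects. Then the same holds for $\X\ct\Y$. The functors $\boxtimes$ and the projections $\pr$ onto the components preserve compact objects.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\E$ be the enriched monoidal category whose objects are finite lists of weights, multiplied by concatenation. The category $\E(\um,\underline\nu)$ is generated by lists of unmarked terms, with variables of weights $\um$ and total weights $\underline\nu$, modulo Leibniz complexes. Composition is substitution. All of this is strict on terms, so (i) and (ii) make $\wh\E$ monoidal.

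Restriction to lists of length one is a functor $\res:\wh\E\to\B$. It preserves colimits and the action of $\VV$, and it has fully faithful adjoints on both sides. Write $\ind$ for the left adjoint. In particular $\res$ is a localization.

For a weight $\nu$, the counit of the adjunction gives a map
$$\O(v,v)\otimes_\U\res\mathcal F=\res(\ind\res\mathcal F\otimes Y^\nu)\longrightarrow\res(\mathcal F\otimes Y^\nu).$$
For $\mathcal F=Y^\um$ it is an equivalence by Proposition \ref{p:glue}(1). Hence it is one for all $\mathcal F$. So tensoring with $Y^\nu$ on the right preserves the maps inverted by $\res$, and likewise on the left. Products of the $Y^\nu$ generate $\wh\E$, so (iii) applies. We obtain a monoidal structure with
$$\X\ct\Y=\O(v,v)\otimes_{\U\otimes\U}(\X\otimes\Y).$$
The term $v_1v_2$ gives $\boxtimes$, and the Leibniz complex gives (1).

Morphisms between straight words in two variables weakly lower the weight of the part starting at $v_2$. The blocks where this weight is constant are $\R\otimes\R$. So the complexes supported on single blocks form a semiorthogonal decomposition of $\O(v,v)$, ordered as in (2). By Lemma \ref{l:basis}, standard terms are the representable modules of the blocks, extended by zero. Each component is therefore a submodule for both right actions, and is free over $\U\otimes\U$. Tensoring with $\X\otimes\Y$ gives (2).

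In (3), the relative tensor product may be formed on compact objects. It is generated by the objects $x\boxtimes y$, and each projection takes such an object to $x\otimes y$ or to zero.
\end{proof}

\subsection{The half-braiding}

Let $\mathsf r_\lambda=\O(v,r_\lambda)\otimes_\U(-):\B\to\B$. Put $\V(\lambda)=\mathsf r_\lambda(\one)$, with highest weight object $\bv_+=r_\lambda(1)$.

\begin{proposition}\label{p:braid}
The functor $\mathsf r_\lambda$ is a $\VV$-linear endomorphism of the $\B$-bimodule $\B$. Consequently there are equivalences
$$c_\X:\X\ct\V(\lambda)\simeq\mathsf r_\lambda(\X)\simeq\V(\lambda)\ct\X,$$
natural and $\VV$-linear in $\X$, which satisfy the hexagon axiom. For $x\in\X_\mu$ we have $c_\X(x\boxtimes\bv_+)\cong q^{-(\lambda,\mu)}\bv_+\boxtimes x$.
\end{proposition}

\begin{proof}
Let $\M_0$ be defined like $\E$, with one entry of each list marked. Its morphisms are lists of terms without red brackets, in which the marked term contains the marked variable. Let $\M$ consist of two copies of $\M_0$, with inclusions $i_0,i_1$. We add morphisms from copy $0$ to copy $1$, given by such lists containing exactly one red bracket, labelled $\lambda$.

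Concatenation makes $\M_0$ and $\M$ into $\E$-bimodules. The functors $i_0,i_1$ and the forgetful functor $\M_0\to\E$ are bimodule maps. Define $\res$ on $\wh\M_0$ as before, and on $\wh\M$ by restricting to lists of length one in copy $1$.

Proposition \ref{p:glue}(1) holds for marked profiles. So, as in the last proof, both localizations are $\B$-bimodules with underlying category $\B$. The forgetful functor and $i_1$ commute with $\res$, and so identify both with the regular bimodule. It remains to show that $\Psi=\res\circ\,\hat i_0$ factors through $\res$. It then descends to a bimodule map, which is $\Psi\circ\ind=\mathsf r_\lambda$.

Call $\mathcal F\in\wh\M_0$ \emph{good} if $\Psi$ inverts the counit $\ind\res\mathcal F\to\mathcal F$. Good objects are closed under colimits and the action of $\VV$. By Proposition \ref{p:glue}(2), $Y^\um$ is good when its first or last entry is marked.

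In general write $Y^\um=Y^{\um'}\otimes Y^{\um''}$, where $\um'$ ends at the mark. The counit of $Y^{\um'}$ is inverted by both $\res$ and $\Psi$, and this remains so after tensoring with $Y^{\um''}$. So it is enough that $\ind\res Y^{\um'}\otimes Y^{\um''}$ be good. That object is built from lists whose first entry is marked. Hence all objects are good.

The two module structures on $\mathsf r_\lambda$ come from the terms $v_1r(v_2)$ and $r(v_1)v_2$. The red moves identify these with $r(v_1v_2)$, in degrees $0$ and $-(\lambda,\wgt v_2)$. This gives the last formula.
\end{proof}

\subsection{Comparison with KLRW categories}

\begin{proposition}\label{p:klrw}
$\V(\lambda_1)\ct\cdots\ct\V(\lambda_\ell)\simeq\D(T^\ul)$ as 2-representations. Under this equivalence, $(-)\boxtimes\bv_+$ appends a red letter.
\end{proposition}

\begin{proof}
By Propositions \ref{p:glue}(2) and \ref{p:braid}, the left side is $\D(\wt T^\ul)\otimes_\U\one$. This is the quotient of $\D(\wt T^\ul)$ by the violating words. Identify it with the complexes vanishing on violating words, and let $\bar z$ be the image of a word $z$. Since $H^0(\bar z)$ is the projective $T^\ul$-module of $z$, it suffices to show that $\bar z$ is concentrated in degree zero. We induct on the length of $z$, adapting the argument of Kang and Kashiwara \cite{KK}; compare also \cite{NV}.

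Appending a letter preserves the subcategory generated by violating words. So, given that $N=\bar z$ is a module, we must project $N\cdot r$ and $N\cdot i$. By Lemma \ref{l:shuffle}, juxtaposition is exact. The same lemma gives $(N\cdot r)(u)=N(u\setminus r)$ up to shift, which already vanishes on violating words.

For $N\cdot i$, it suffices to find an injection $\gamma:i\cdot N\to N\cdot i$ which is bijective on violating words. Indeed $i\cdot N$ is generated by violating words, so the projection is then the cokernel of $\gamma$. By Lemma \ref{l:shuffle}, both modules take the value $\delta_{ij}N(u)[x]$ on a word $ju$, where $x$ is the dot on the new strand.

Let $\omega$ move the first letter $a$ of $iu$ to the end, and let $\gamma_u:iu\to ui$ be the corresponding product of crossings. For morphisms $iu'\to ui$, write $f\equiv f'$ if they have the same terms carrying the first letter to the last. By Lemma \ref{l:shuffle}, $f-f'$ then lies in the summands with $z_\sigma$ violating. So $f$ and $f'$ induce the same map $N(u)[x]\to(N\cdot i)(iu')$.

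Now $\gamma_u\equiv\zeta(a,u)\,\omega$, and this expression is natural in $u$. So the $\gamma_u$ give a $k[x]$-linear isomorphism of modules from $N[x]$ to the restriction of $N\cdot i$ to words beginning with $i$. Its adjoint is a map $\gamma$ which is bijective on violating words.

Let $m=\prod(x-x_y)$ over the letters $y$ of $u$ labelled $i$. Put
$$\theta=m\,\zeta(a,u)\,\omega,\qquad\theta'=\prod_y\zeta(y,a)\,\omega^{-1},$$
the last product being over black letters with other labels. These are natural in $u$. They lie in $\wt T^\ul$, because the transposition of adjacent letters labelled $i$ is $\psi(x_a-x_b)-1$. The composite $\theta'\theta$ is a polynomial in $x$ with leading coefficient $\pm1$. It is thus injective on $N[x]$, and hence on $i\cdot N$. Since $\theta\equiv m\gamma_u$, the map induced by $\theta$ is $m\gamma$. So $\gamma$ is injective.
\end{proof}

\section{Cups and caps}

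Write $\V=\V(\lambda)$ and $\V^*=\V(\lambda^*)$. Let $\bv_\pm$ and $\bw_\pm$ be their extremal objects from (F3). We work in the homotopy category $h\B$, an ordinary monoidal category.

\subsection{Duality}

A morphism $\one\to\X$ is given by an object of $\X_0$ killed by all $F_i$. A morphism $\X\to\one$ is given by a functor $\X_0\to\D(k)$ killing the images of all $F_i$. So (F4) and Proposition \ref{p:klrw} give
$$\coev:\one\to\V\ct\V^*,\qquad\ev:\V^*\ct\V\to\one .$$
The first is the object $L$. The second is the derived tensor product with the invariant left module over $T^{\lambda^*,\lambda}$.

For any pair of morphisms of this shape, define components
$$L_\mu=\pr(\coev)\in\V_\mu\otimes\V^*_{-\mu},\qquad e_\mu=\ev\circ\,\boxtimes:\V^*_{-\mu}\otimes\V_\mu\to\D(k).$$
The object $\coev$ is a finite extension of the $\boxtimes L_\mu$, and $\ev$ vanishes in nonzero weights. Hence the two zigzag composites $Z:\V\to\V$ and $Z^*:\V^*\to\V^*$ satisfy
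\begin{equation}\label{e:zig}
Z|_{\V_\mu}=(1\otimes e_\mu)(L_\mu\otimes1),\qquad Z^*|_{\V^*_{-\mu}}=(e_\mu\otimes1)(1\otimes L_\mu).
\end{equation}

\begin{proposition}\label{p:dual}
$\V^*$ is both a left and a right dual of $\V$ in $h\B$.
\end{proposition}

\begin{proof}
Being killed by the $E_i$, the module $L$ is supported on words ending in a red letter. In weight zero, these words are sums of shifts of $\bv_-\boxtimes\bw_+$, whose endomorphism ring is $k$. As $L$ is simple, its value on this projective is one-dimensional. By the ordering in Proposition \ref{p:tensor}(2), $L_{w_0\lambda}$ is a shift of $\bv_-\otimes\bw_+$. For the same reason, $\ev(\bw_-\boxtimes\bv_+)$ is one-dimensional.

Proposition \ref{p:tensor}(1) shows that $\ev(x\boxtimes F_iy)$ is a shift of $\ev(F_ix\boxtimes y)$. Apply this along a path from $\lambda$ to $w_0\lambda$ as in (F3):
$$\ev(\bw_+\boxtimes F_{i_m}^{n_m}\cdots F_{i_1}^{n_1}\bv_+)\cong\ev(F_{i_1}^{n_1}\cdots F_{i_m}^{n_m}\bw_+\boxtimes\bv_+)\quad\text{up to shift.}$$
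The reversed path is of the same kind for $\lambda^*$, so the multiplicity $\prod n_j!$ occurs on both sides. Hence $\ev(\bw_+\boxtimes\bv_-)$ is one-dimensional.

By \eqref{e:zig}, $Z^*\bw_+$ is a shift of $\bw_+$, and $Z\bv_-$ is a shift of $\bv_-$. Write $Z\bv_+=M\otimes\bv_+$ with $M\in\D(k)$. Since $Z$ commutes with the $F_i$, the complex $M$ must be one-dimensional.

An endomorphism of $\V$ in $\B$ which fixes $\bv_+$ is an equivalence. Indeed, it commutes with the quotient functor $\U^\lambda\to\V$, which is surjective on morphisms between words. So it is surjective, hence bijective, on the finite-dimensional morphism spaces of $T^\lambda$.

Thus $Z$ and $Z^*$ are invertible. Since $(Z\ct1)\coev=(1\ct Z^*)\coev$, replacing $\coev$ by $(Z^{-1}\ct1)\coev$ makes both zigzags the identity. Exchanging $\lambda$ and $\lambda^*$ gives the duality on the other side.
\end{proof}

\subsection{Proof of Theorem \ref{t:tangle}}

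The full monoidal subcategory of $h\B$ generated by the $\V(\lambda)$ is rigid, by Proposition \ref{p:dual}. Its Drinfeld center is therefore a rigid braided category \cite{EGNO}. Proposition \ref{p:braid} lifts each $\V(\lambda)$ to the center.

In a braided category a left dual is also a right dual. Fix duality data on both sides, in the center:
$$\coev,\quad\ev,\qquad\coev':\one\to\V^*\ct\V,\quad\ev':\V\ct\V^*\to\one.$$
Assign these to the four kinds of extremum, and assign braidings to crossings.

Regular isotopy is generated by exchanging distant pieces, cancelling zigzags, the second and third Reidemeister moves, and sliding a strand past an extremum \cite{FY,Tu}. All of these hold by the axioms of a braided category with duals. Proposition \ref{p:klrw} identifies the sources and targets of the resulting functors. \qed

\medskip
Curls give invertible functors: up to regular isotopy, a right-hand curl cancels a left-hand curl of the opposite sign. So the right-hand curl of sign $\pm$ acts on $\V_\lambda=\D(k)$ by a one-dimensional complex $\ell_\pm$.

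Let $\tau$ be a long diagram of $K$, with writhe $w$ and rotation number $\rho$. We normalize $\rho$ to be $0$ on the straight line and $1$ on a right-hand curl, so that $\rho\equiv w$ modulo $2$. Write $\Phi_\tau\bv_+=M_\tau\otimes\bv_+$, and define
\begin{equation}\label{e:H}
H_{\g,\lambda}(K)=H^*\bigl(M_\tau\otimes\ell_+^{-(\rho+w)/2}\otimes\ell_-^{-(\rho-w)/2}\bigr).
\end{equation}
Any curl can be slid to the bottom of the knot by regular isotopy. So \eqref{e:H} is unchanged by all Reidemeister moves. Long knots are the same as oriented knots, and stacking is connected sum. This proves the invariance in Theorem \ref{t:main}, and part (3).

\section{Finiteness}

\subsection{Matrix coefficients of a crossing}

Let $c=c_\V:\V\ct\V\to\V\ct\V$. The \emph{matrix coefficients} of $c^{\pm1}$ are the functors
$$\pr\circ\,c^{\pm1}\circ\boxtimes:\V_{\mu_1}\otimes\V_{\mu_2}\to\V_{\mu_1'}\otimes\V_{\mu_2'}.$$
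Call a functor \emph{elementary} if it has the form $x\otimes y\mapsto u(y)\otimes u'(x)$, where $u$ and $u'$ preserve compact objects.

\begin{theorem}\label{t:split}
For each matrix coefficient $C$ of $c^{\pm1}$, there is a finite-dimensional bigraded vector space $\Lambda$, of nonzero Euler characteristic, such that $\Lambda\otimes C$ is a finite extension of elementary functors.
\end{theorem}

\begin{proof}
We treat $c$. For $c^{-1}$, exchange the roles of the two inputs.

The action defines a morphism $\mathrm{act}:\U^{\mu_1}\otimes\V_{\mu_1}\to\V$ in $\B$, with $1_{\mu_1}\otimes x\mapsto x$. The half-braiding is natural and $\VV$-linear, so
$$c(x\boxtimes y)\cong(1\ct\mathrm{act})\bigl(c_{\U^{\mu_1}}(1_{\mu_1}\boxtimes y)\otimes x\bigr),$$
functorially in $x$ and $y$. The morphism $1\ct\mathrm{act}$ preserves each component of the semiorthogonal decomposition, so it commutes with $\pr$.

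Put $\nu=\mu_1-\mu_2'$. If $\nu$ is not a sum of simple roots then $C=0$. Otherwise $C$ is the composite
\begin{equation}\label{e:factor}
\V_{\mu_1}\otimes\V_{\mu_2}\xrightarrow{\ x\otimes y\,\mapsto\,M(y)\otimes x\ }\V_{\mu_1'}\otimes\D(R_\nu)\otimes\V_{\mu_1}\xrightarrow{\ 1\otimes\mathrm{act}\ }\V_{\mu_1'}\otimes\V_{\mu_2'},
\end{equation}
where $M(y)=\pr\,c_{\U^{\mu_1}}(1_{\mu_1}\boxtimes y)$. The functor $M$ preserves compact objects, by Proposition \ref{p:tensor}(3) and because the half-braiding is an equivalence.

By Proposition \ref{p:klrw}, the functor $\mathrm{act}$ in \eqref{e:factor} is given by an ordinary finite-dimensional graded bimodule. Choose homogeneous polynomial generators of $Z_\nu$. Let $p_1,\dots,p_d$ be powers of them which act by zero on this bimodule. Let $\mathrm{Kos}$ be the Koszul complex of the $p_j$ over $Z_\nu$, and put $M'=\mathrm{Kos}\otimes_{Z_\nu}M$.

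Replacing $M$ by $M'$ in \eqref{e:factor} replaces $C$ by $\Lambda\otimes C$. Here $\Lambda$ is an exterior algebra, with Euler characteristic $\prod(1-q^{\deg p_j})\neq0$. By (F1), $\mathrm{Kos}\otimes_{Z_\nu}R_\nu$ has finite-dimensional cohomology. So for every idempotent $e\in R_\nu$, the functor
$$u_e=\bigl(1\otimes\Hom(eR_\nu,-)\bigr)\circ M':\V_{\mu_2}\to\V_{\mu_1'}$$
preserves compact objects.

By (F1), the indecomposable projective $R_\nu$-bimodules are shifts of $R_\nu e\otimes e'R_\nu$, with $e,e'$ primitive idempotents. Their multiplicities in the minimal resolution of the diagonal bimodule are the dimensions of Tor groups between simple modules. By (F1) and (F2), this resolution is finite.

So the identity of $\D(R_\nu)$ is a finite extension of functors $\Hom(eR_\nu,-)\otimes e'R_\nu$. Insert it in the middle of \eqref{e:factor}. Then $\Lambda\otimes C$ is a finite extension of the functors
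$$x\otimes y\longmapsto u_e(y)\otimes\mathrm{act}(e'R_\nu\otimes x).$$
The second factor is a summand of a sum of composites of the $F_i$, so it too preserves compact objects.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

It remains to prove (1) and (2). Present $K$ as the closure of a braid on $n$ strands. Let $\tau$ be the long diagram obtained by closing all strands but the first, on the right. Then $\Phi_\tau$ is a composite of functors $1\ct\Phi\ct1$, where $\Phi$ is $\coev$, $c^{\pm1}$ or $\ev'$.

\emph{A state sum.} Since $\V$ has finitely many weights, each $\Phi\circ\boxtimes$ is a finite extension of functors $\boxtimes\circ C$, with $C$ a matrix coefficient of $\Phi$. By naturality and associativity of $\boxtimes$, the same holds for $1\ct\Phi\ct1$, with coefficients $1\otimes C\otimes1$.

Consequently $\Phi_\tau$ is a finite extension of functors $\Phi_s$, indexed by the labellings $s$ of the edges of $\tau$ by weights. The functor $\Phi_s$ is obtained by evaluating the diagram in the \emph{symmetric} monoidal category $\VV$. Crossings are replaced by matrix coefficients, cups by the $L_\mu$, and caps by the components $e'_\mu$ of $\ev'$.

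By \eqref{e:zig}, $L_\mu$ is the unit of a duality between $\V_\mu$ and $\V^*_{-\mu}$ in $\VV$. Likewise $e'_\mu$ is the counit of such a duality. Joining them along $\V^*_{-\mu}$ gives an autoequivalence $G_\mu$ of $\V_\mu$. This is the contribution of one closing arc.

\emph{Finite dimension.} Apply Theorem \ref{t:split} at every crossing, and let $\Lambda_s$ be the tensor product of the spaces $\Lambda$. Then $\Lambda_s\otimes\Phi_s$ is a finite extension of diagrams in which every crossing is an elementary functor.

In such a diagram the crossings are just the symmetry of $\VV$, with functors $u,u'$ placed on the strands. Because $K$ has one component, the diagram is a single open strand. Its value is the composite of the functors $u$, $u'$ and $G_\mu$, in the order in which the knot meets them. All of these preserve compact objects.

Since $\Lambda_s\ne0$, it follows that $\Phi_s$ preserves compact objects, and hence so does $\Phi_\tau$. In particular $M_\tau$ is a compact object of $\D(k)$. This proves (1).

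\emph{Euler characteristic.} By (F1), (F3) and Proposition \ref{p:tensor}, $\K(\V\ct\V)=V_\lambda\otimes V_\lambda$. The $F_i$ act by the standard coproduct $F_i\otimes K_i+1\otimes F_i$. The map $[c]$ commutes with the $F_i$, and sends $x\otimes\bv_+$ to $q^{-(\lambda,\mu)}\bv_+\otimes x$ for $x$ of weight $\mu$. These vectors generate $V_\lambda\otimes V_\lambda$ under the $F_i$, so the two properties determine $[c]$. The braiding $\check R$ of $U_q(\g)$-modules whose quasi-$R$-matrix lies in $U^-\otimes U^+$ has both properties. Hence $[c]=\check R$.

Let $g=\bigoplus[G_\mu]\in\operatorname{End}(V_\lambda)$, and let $B$ be the operator of the braid on $V_\lambda^{\otimes n}$. We claim that
\begin{equation}\label{e:trace}
[\Phi_\tau]=\tr_{2,\dots,n}\bigl(B\circ(1\otimes g^{\otimes(n-1)})\bigr).
\end{equation}
Both sides are sums over the labellings $s$. Multiply the $s$-th terms by the nonzero scalar $\chi(\Lambda_s)$. Both then expand into the same signed sum over diagrams with elementary crossings, since the extensions are finite and use no summands. For such a diagram, the partial trace is the product of the operators $[u]$, $[u']$ and $[G_\mu]$ along the strand. That is the class of the composite functor. This proves \eqref{e:trace}.

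Apply \eqref{e:trace} to the positive curl. It acts on the cyclic module $V_\lambda$ by $\chi(\ell_+)$, so $\tr_2(\check R(1\otimes g))$ is a nonzero scalar. The map $g\mapsto\tr_2(\check R(1\otimes g))$ is injective, because the partial transpose of $\check R$ is a braiding with the dual module and so is invertible. The pivotal element of $U_q(\g)$ is sent to the ribbon scalar $t$. Hence $g$ is the pivotal element times a nonzero scalar $\gamma$.

So \eqref{e:trace} is $\gamma^{n-1}$ times the partial quantum trace of $B$. That partial trace is the scalar $t^w\bar J_K$, where $\bar J_K$ is the zero-framed Reshetikhin--Turaev invariant divided by the quantum dimension \cite{RT}. In particular $\chi(\ell_\pm)=\gamma t^{\pm1}$. Our diagram has $\rho=n-1$. The factors $\gamma^{n-1}t^w$ therefore cancel in \eqref{e:H}, and $\chi(H_{\g,\lambda}(K))=\bar J_K$. This proves (2). \qed

\end{document}
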